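\documentclass{article}

\usepackage{amsmath,amssymb}
\usepackage{amsthm}
\usepackage{fullpage}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{\Large Bounded Products of Dense Sets of Permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Bogolyubov theorem for the symmetric group with an absolute number of factors. If $n$ is large and $A\subseteq S_n$ has density at least $e^{-D}$, where $1\leq D\leq n/\log^2 n$, then $(A^{-1}A)^{488}$ contains the alternating group on all but $O(D/\log(n/D))$ of the points. Keevash and Lifshitz obtained such a conclusion for $D\leq n^{1-\varepsilon}$, with a number of factors depending on $\varepsilon$. Our bound on the number of omitted points is optimal up to a constant, and for spread sets no point is omitted. The proof is combinatorial, and it works at densities where a bounded number of random steps need not mix in $L^2$.
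\end{abstract}

\section{Introduction}\label{sec:intro}

Bogolyubov's problem in a finite group asks whether a product of boundedly many copies of a dense set and of its inverse must contain a large subgroup. We study this problem in the symmetric group $S_n$. The density of $A\subseteq S_n$ is $\mu(A)=|A|/n!$. For $V\subseteq[n]$ we write $\Alt(V)$ for the group of even permutations that fix every point outside $V$. Logarithms are natural.

For sets of density at least $Cn^{-1/3}$ the problem is solved by the quasirandomness of the alternating group \cite{gowers,nikolov-pyber}. Keevash and Lifshitz \cite{keevash-lifshitz} reached much smaller sets by means of a sharp hypercontractive inequality. They showed that for every $\varepsilon>0$ there is $M=M(\varepsilon)$ such that, if $\mu(A)\geq \exp(-n^{1-\varepsilon})$, then a product of $M$ copies of $A$ and $A^{-1}$ contains a group $\Alt(V)$ whose density is polynomial in $\mu(A)$. For the special linear groups over finite fields, Evra, Kindler and Lifshitz \cite{evra-kindler-lifshitz} proved a theorem of this kind with four factors. This leaves the question whether the number of factors in $S_n$ can be made independent of $\varepsilon$. We show that it can.

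The problem reduces to sets that do not concentrate on any partial assignment. A nonempty set $A\subseteq S_n$ is {\it $K$-spread} if, for all $t\geq 1$, all distinct $i_1,\ldots,i_t\in[n]$ and all $j_1,\ldots,j_t\in[n]$, a uniformly random $a\in A$ satisfies
$$\bP\left(a(i_1)=j_1,\ldots,a(i_t)=j_t\right)\leq (K/n)^t.$$
This forces $K\geq1$. Up to the value of the parameter, these are the {\it global} sets of \cite{keevash-lifshitz}.

The method of \cite{keevash-lifshitz} bounds the spectrum of the random walk generated by a spread set and concludes that the walk mixes. For such an argument the dependence on $\varepsilon$ is unavoidable. There are $O(1)$-spread sets of density at least $e^{-D}$ whose walk needs $\Omega(\log n/\log(n/D))$ steps to mix in $L^2$ (see Appendix \ref{app:examples}). We expect that covering the group is much easier than mixing in it.

\begin{conjecture}\label{conj:main}
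For every $K$ there are $\delta>0$ and $M$ such that every $K$-spread set $A\subseteq S_n$ with $\mu(A)\geq e^{-\delta n}$ satisfies $\Alt([n])\subseteq(A^{-1}A)^M$.
\end{conjecture}

The order of the exponent cannot be improved, since the stabilizer of a set of size $n/2$ is $2e$-spread and has density at least $2^{-n}$. Our main result falls short of the conjecture by a logarithmic factor in the exponent. The conjecture itself remains open.

\begin{theorem}\label{thm:main}
There is a universal constant $c>0$ with the following property. Let $n\geq3$ and $r\geq1$ be integers. Let $A\subseteq S_n$ be $K$-spread with $\mu(A)\geq e^{-D}$, where
$$1\leq D\leq \frac{cn}{(K\log n)^{1+1/r}}.$$
Then $\Alt([n])\subseteq (A^{-1}A)^{188+150r}$.
\end{theorem}

The proof starts inside a direct product of alternating groups acting on disjoint blocks. A counting argument shows that a bounded power of $A^{-1}A$ takes any prescribed values on all but $O(D)$ of the blocks, with no control on the remaining ones. We apply this twice, and arrange that the two uncontrolled sets of blocks are disjoint. The two errors then cancel in a commutator. This gives an entire subgroup, with no error at all.

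We then choose the blocks at random. The spread lemma provides an element of $A$ that moves many prescribed quadruples of points into prescribed blocks. Conjugating by it, we obtain $\Alt(W)$ for most sets $W$ of size about $n/(K\log n)$. A second use of the spread lemma gives every even permutation of small support.

It remains to approximate an arbitrary even permutation up to an error of small support. The same two tools are enough for this.

In \S\ref{sec:applications} we remove the spreadness assumption by fixing a few points.

\begin{corollary}\label{cor:general}
Let $n$ exceed a universal constant, and let $A\subseteq S_n$ satisfy $\mu(A)\geq e^{-D}$, where $1\leq D\leq n/\log^2n$. Then there is $I\subseteq[n]$ such that
$$|I|\leq\frac{10D}{\log(n/D)}\qquad\text{and}\qquad \Alt([n]\setminus I)\subseteq(A^{-1}A)^{488}.$$
\end{corollary}

The bound on $|I|$ is optimal up to the constant (see Appendix \ref{app:examples}). In the range considered by Keevash and Lifshitz we get the following statement.

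\begin{corollary}\label{cor:polynomial}
Let $0<\varepsilon<1$, let $n\geq n_0(\varepsilon)$, and let $A\subseteq S_n$ satisfy $\mu(A)\geq\exp(-n^{1-\varepsilon})$. Then $(A^{-1}A)^{488}$ contains a subgroup of density at least $\frac12\mu(A)^{10/\varepsilon}$.
\end{corollary}

\section{Applications to Bogolyubov's Problem}\label{sec:applications}

Here we deduce both corollaries from Theorem \ref{thm:main}. We pass to a spread subset by the standard maximality argument, as in \cite{alwz,kupavskii-zakharov}. We use the inequality
\begin{equation}\label{eq:falling}
\frac{n!}{(n-t)!}\geq\left(\frac ne\right)^t,\qquad 0\leq t\leq n.
\end{equation}
It holds because the geometric mean of the $t$ largest factors of $n!$ is at least $(n!)^{1/n}\geq n/e$.

\begin{proposition}\label{prop:restriction}
Let $\mu(A)\geq e^{-D}$ and $K>e$. There are a set $I\subseteq[n]$ with $|I|\leq D/\log(K/e)$ and a set $A'\subseteq\Sym([n]\setminus I)$ with $A'^{-1}A'\subseteq A^{-1}A$, such that $A'$ is $K$-spread and has density at least $e^{-D}$ in $\Sym([n]\setminus I)$.
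\end{proposition}

\begin{proof}
Let $a$ be uniform in $A$. Choose a set $I$ of largest size for which some injection $x:I\to[n]$ satisfies
$$\bP(a|_I=x)\geq(K/n)^{|I|}.$$
The empty set is a candidate. By (\ref{eq:falling}) this probability is at most $e^D(e/n)^{|I|}$, which gives the bound on $|I|$.

Let $A_x=\{a\in A;\;a|_I=x\}$, pick $a_0\in A_x$, and put $A'=a_0^{-1}A_x$. The elements of $A'$ fix $I$ pointwise, and $A'^{-1}A'\subseteq A^{-1}A$. By the maximality of $I$, any $t\geq1$ further prescribed values have probability at most $(K/n)^t\leq(K/(n-|I|))^t$ in $A_x$. Hence $A'$ is $K$-spread. Finally, by (\ref{eq:falling}),
$$\frac{|A'|}{(n-|I|)!}\geq \left(\frac Kn\right)^{|I|}e^{-D}\frac{n!}{(n-|I|)!}\geq e^{-D}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:general}]
Put $R=n/D\geq\log^2n$ and $K=eR^{1/10}$. Proposition \ref{prop:restriction} gives $I$ and $A'$ with $|I|\leq10D/\log R$. For large $n$ the number $n'=n-|I|$ is at least $n/2$, and
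$$(K\log n')^{3/2}\leq e^{3/2}R^{3/20}R^{3/4}=e^{3/2}R^{9/10}\leq \frac{cR}{2}\leq\frac{cn'}{D}.$$
Hence Theorem \ref{thm:main} applies to $A'$ with $r=2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:polynomial}]
If $\mu(A)\geq1/e$, apply Corollary \ref{cor:general} with $D=1$. For large $n$ the set $I$ is empty, and the subgroup has density $1/2$. Otherwise put $D=\log(1/\mu(A))\leq n^{1-\varepsilon}$. Then $|I|\leq10D/(\varepsilon\log n)$, and the density of $\Alt([n]\setminus I)$ is at least $\frac12n^{-|I|}\geq\frac12e^{-10D/\varepsilon}$.
\end{proof}

\section{Proofs}\label{sec:proofs}

Let $A,K,D$ and $r$ be as in Theorem \ref{thm:main}, and write $S=A^{-1}A$. The set $S$ is symmetric and contains the identity. Replacing $A$ by $a_0^{-1}A$ with $a_0\in A$ does not change $S$, the density or the spreadness. We may therefore assume that $A\subseteq S$.

We quote two results. The first is Ore's theorem \cite{ore}: every element of an alternating group on at least five points is a commutator of two elements of that group. The second is the spread lemma. It originates in the work of Alweiss, Lovett, Wu and Zhang \cite{alwz}, and the form below is due to \cite{fknp,rao}; see also \cite{mnsz}.

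\begin{lemma}\label{lem:spread}
There is a universal constant $C_0\geq4$ with the following property. Let $\ell\geq2$, and let $Z$ be a random subset of a finite set $\Omega$ with $|Z|\leq\ell$ and $\bP(F\subseteq Z)\leq q^{|F|}$ for all $F\subseteq\Omega$. Let $X$ contain each element of $\Omega$ independently with probability $p\geq C_0q\log\ell$. Then, with probability at least $0.999$, the set $X$ contains some possible value of $Z$.
\end{lemma}

The lemma is often stated with probability $0.9$. A union of three independent samples gives $0.999$.

We take $c=1/(5120C_0^2)$ and set
$$L=C_0K\log n,\qquad N=\left\lfloor\frac{n}{4L}\right\rfloor,\qquad k=\left\lfloor\frac N2\right\rfloor,\qquad\rho=\frac{80D}{N}.$$
Since $D\geq1$, the hypothesis of the theorem gives $n\geq5120C_0L$. In particular $n\geq1000$, $N\geq n/(8L)$ and $k\geq N/3$. The hypothesis also gives $\rho\leq(8C_0)^{-1}(K\log n)^{-1/r}$. Hence
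\begin{equation}\label{eq:parameters}
\rho\leq1,\qquad N\geq20D,\qquad \rho^r\leq\frac1{8L}.
\end{equation}

We begin with direct products. Let $G=G_1\times\cdots\times G_m$ be a product of finite groups, and write $G_J=\prod_{j\in J}G_j$ for $J\subseteq[m]$. For $B\subseteq G$ and $x\in G_1$, let $B_x=\{y;\;(x,y)\in B\}$. We define by induction on $m$ what it means for $B$ to be {\it thick on} a set $V\subseteq[m]$.
\begin{itemize}
\item If $m=0$, it means that $B$ is nonempty.
\item If $1\notin V$, it means that $B_x$ is thick on $V$ for some $x\in G_1$.
\item If $1\in V$, it means that $B_x$ is thick on $V\setminus\{1\}$ for at least $\frac23|G_1|$ elements $x\in G_1$.
\end{itemize}
This is an ordered relative of the thickness of Raz and McKenzie \cite{raz-mckenzie}. Let $\nu$ be the law of a random subset of $[m]$ that contains each element independently with probability $1/3$. The next two lemmas are proved in Appendix \ref{app:counting}.

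\begin{lemma}\label{lem:thick}
For every $B\subseteq G$ we have $\nu\{V;\;B\text{ is thick on }V\}\geq|B|/|G|$.
\end{lemma}

\begin{lemma}\label{lem:six}
Let $\cT$ be a family of subsets of $[m]$ with $\nu(\cT)\geq e^{-D}$. Then there are $V_1,\ldots,V_6\in\cT$ whose union omits at most $5D$ elements of $[m]$.
\end{lemma}

\begin{proposition}\label{prop:projection}
Let $G=G_1\times\cdots\times G_m$ be a subgroup of $S_n$. There is $E\subseteq[m]$ with $|E|\leq5D$ such that $S^{12}\cap G$ projects onto $G_{[m]\setminus E}$.
\end{proposition}

\begin{proof}
Some left coset of $G$ contains at least $e^{-D}|G|$ elements of $A$. Write this coset as $aG$ with $a\in A$, and put $B=a^{-1}A\cap G$. Then $B\subseteq S\cap G$ and $|B|\geq e^{-D}|G|$. By Lemmas \ref{lem:thick} and \ref{lem:six}, $B$ is thick on six sets whose union omits a set $E$ of at most $5D$ indices. List each of these six sets twice. It now suffices to prove the following claim: if $B^1,\ldots,B^{12}\subseteq G$ are sets that are thick on $V_1,\ldots,V_{12}$ respectively, and every index in $J$ lies in at least two of the $V_i$, then the product of these twelve sets projects onto $G_J$.

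We use induction on $m$, the case $m=0$ being clear. Fix a target in $G_J$. Let $X_i$ be the set of $x\in G_1$ for which $B^i_x$ is thick on $V_i\setminus\{1\}$. Every $X_i$ is nonempty. If $1\in J$, then two of the $X_i$ have more than $|G_1|/2$ elements, so $X_1\cdots X_{12}=G_1$. In this case choose $x_i\in X_i$ whose product is the first coordinate of the target. If $1\notin J$, choose $x_i\in X_i$ arbitrarily. Apply the induction hypothesis to the sets $B^i_{x_i}$.
\end{proof}

Proposition \ref{prop:projection} says nothing about the coordinates in $E$. We remove them by pairing the proposition with a second application on the complement of $E$. Using commutators to shrink supports is a classical device in permutation groups; see for example \cite{babai-beals-seress}.

\begin{proposition}\label{prop:blocks}
Let $b_1,\ldots,b_m\subseteq[n]$ be disjoint sets, each of size at least five. There is $J\subseteq[m]$ with $|J|\geq m-10D$ such that
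$$\prod_{j\in J}\Alt(b_j)\subseteq S^{48}.$$
\end{proposition}

\begin{proof}
Let $G_j=\Alt(b_j)$. Apply Proposition \ref{prop:projection} to $G=G_{[m]}$, and call the exceptional set $E_1$. Apply it again to $G'=G_{[m]\setminus E_1}$, and call the exceptional set $E_2\subseteq[m]\setminus E_1$. Put $J=[m]\setminus(E_1\cup E_2)$.

Let $g\in G_J$. By Ore's theorem, $g=xyx^{-1}y^{-1}$ with $x,y\in G_J$. Choose $\tilde x\in S^{12}\cap G$ that agrees with $x$ on $J$ and is trivial on $E_2$. Choose $\tilde y\in S^{12}\cap G'$ that agrees with $y$ on $J$. Since $\tilde y\in G'$, it is trivial on $E_1$. Thus in every coordinate outside $J$ one of the two elements is trivial. Hence $g=\tilde x\tilde y\tilde x^{-1}\tilde y^{-1}\in S^{48}$.
\end{proof}

So far we have used only the density of $A$. Spreadness allows us to move prescribed points into random blocks. Color the points of $[n]$ independently and uniformly with $N$ colors, and let $b_1,\ldots,b_N$ be the color classes. Call the coloring {\it regular} if every class has at least five points.

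\begin{proposition}\label{prop:routing}
Let $T_1,\ldots,T_N\subseteq[n]$ be fixed disjoint sets, each of size at most four. With probability at least $0.998$, the coloring is regular and there is $a\in A$ such that $a(T_j)\subseteq b_j$ for all $j$.
\end{proposition}

\begin{proof}
For $a\in A$ define
$$Z_a=\{(a(t),j);\;j\in[N],\ t\in T_j\}\subseteq[n]\times[N].$$
This set has at most one element in each row $\{u\}\times[N]$, so $|Z_a|\leq n$. A pair $(u,j)$ lies in $Z_a$ exactly when $a$ maps one of the at most four points of $T_j$ to $u$. Hence, for uniform $a\in A$,
$$\bP(F\subseteq Z_a)\leq(4K/n)^{|F|}\qquad\text{for all }F\subseteq[n]\times[N].$$
Let $X$ contain each pair independently with probability $1/N\ge 4L/n$. By Lemma \ref{lem:spread}, $X$ contains some $Z_a$ with probability at least $0.999$.

Now replace the rows of $X$, one at a time, by independent rows that consist of a single uniformly random element. We claim that no replacement decreases the probability of containing some $Z_a$. Condition on all rows except row $u$. Either the event holds whatever row $u$ is, or there is $Q\subseteq[N]$ such that it holds exactly when row $u$ meets $\{u\}\times Q$. In the second case its probability changes from $1-(1-1/N)^{|Q|}$ to $|Q|/N$, which is at least as large. After all the replacements, $X$ is the graph of a uniform coloring, and $Z_a\subseteq X$ means that $a(T_j)\subseteq b_j$ for all $j$.

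Finally, each $|b_j|$ is binomial with mean $n/N\geq16\log n$. By the Chernoff bound it is smaller than $8\log n$ with probability at most $n^{-2}$. So the coloring fails to be regular with probability at most $1/n\leq0.001$.
\end{proof}

A {\it packing} $P$ is a collection of disjoint subsets of $[n]$ of size four, which we call {\it cells}. We write
$$\Gamma(P)=\prod_{T\in P}\Alt(T).$$
For each regular coloring, fix a set $J\subseteq[N]$ as in Proposition \ref{prop:blocks}. If some $a\in A$ maps every cell of $P$ into a class $b_j$ with $j\in J$, then $a\Gamma(P)a^{-1}\subseteq S^{48}$, and therefore
\begin{equation}\label{eq:fifty}
\Gamma(P)\subseteq S^{50}.
\end{equation}
We call a packing {\it good} if it satisfies (\ref{eq:fifty}).

\begin{lemma}\label{lem:three}
Let $|F|\geq4$ and $g\in\Alt(F)$. There are packings $P_1,P_2,P_3$ inside $F$, each with $\lfloor|F|/4\rfloor$ cells, such that $g\in\Gamma(P_1)\Gamma(P_2)\Gamma(P_3)$.
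\end{lemma}

\begin{proof}
A cycle is a product of two reflections, so $g=\iota_1\iota_2$ with $\iota_1,\iota_2\in\Sym(F)$ and $\iota_1^2=\iota_2^2=1$. The two factors have the same parity. An even involution lies in some $\Gamma(P)$: pair up its transpositions to form cells, and form the remaining cells from fixed points. This settles the case in which both factors are even. If both are odd, let $\tau_i$ be one of the transpositions of $\iota_i$, and write
$$g=(\iota_1\tau_1)(\tau_1\tau_2)(\tau_2\iota_2).$$
The outer factors are even and square to the identity. The middle factor is even and moves at most four points.
\end{proof}

\begin{proposition}\label{prop:random-set}
Let $W$ be a uniformly random subset of $[n]$ of size $4k$. Then
$$\bP\left(\Alt(W)\subseteq S^{300}\right)\geq0.98.$$
\end{proposition}

\begin{proof}
Let $(T_1,\ldots,T_N)$ be a uniformly random sequence of disjoint cells. By Proposition \ref{prop:routing} and averaging, there is one regular coloring with the following property: with probability at least $0.998$ over the cells, some $a\in A$ satisfies $a(T_j)\subseteq b_j$ for all $j$. Fix this coloring. Its set $J$ does not depend on the cells, and $|J|\geq N-10D\geq k$ by (\ref{eq:parameters}). Fix $J'\subseteq J$ of size $k$. Then $\{T_j;\;j\in J'\}$ is a uniformly random packing with $k$ cells, and it is good with probability at least $0.998$.

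Such a packing can be sampled by first choosing $W$ and then partitioning $W$ uniformly into cells. By Markov's inequality, with probability at least $0.98$ the set $W$ has the property that at least $9/10$ of its partitions into cells are good. Fix such a set $W$.

Let $g$ be uniform in $\Alt(W)$. Choose $(P_1,P_2,P_3)$ uniformly among the triples of partitions of $W$ into cells that satisfy $g\in\Gamma(P_1)\Gamma(P_2)\Gamma(P_3)$. Such triples exist by Lemma \ref{lem:three}. The joint law of $(g,P_1,P_2,P_3)$ is invariant under relabeling the points of $W$, so each $P_i$ is a uniform partition. Hence all three are good with probability at least $0.7$, and in that case $g\in S^{150}$. A subset containing more than half of a finite group has square equal to the group. Therefore $\Alt(W)\subseteq S^{300}$.
\end{proof}

We next pass from a random support to an arbitrary one.

\begin{corollary}\label{cor:small}
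Every even permutation that moves at most $N/(8L)$ points lies in $S^{302}$.
\end{corollary}

\begin{proof}
Let $g$ be such a permutation, and let $F$ be its support. For uniform $a\in A$, the random set $Z=a(F)$ satisfies the hypothesis of Lemma \ref{lem:spread} with $q=K|F|/n$ and $\ell=n$. Put $p=2k/(5n)$. Since $k\geq N/3$,
$$C_0q\log n=\frac{L|F|}{n}\leq\frac{N}{8n}\leq p.$$
So a $p$-random set $X\subseteq[n]$ contains some $a(F)$ with probability at least $0.999$. By Markov's inequality, $|X|\leq4k$ with probability at least $0.9$.

If $|X|\leq 4k$, extend $X$ uniformly at random to a set $W$ of size $4k$. Otherwise choose $W$ uniformly. By symmetry, $W$ is a uniform set of size $4k$. By Proposition \ref{prop:random-set} and a union bound, there are $W$ and $a\in A$ with $a(F)\subseteq W$ and $\Alt(W)\subseteq S^{300}$. Then $aga^{-1}\in S^{300}$, so $g\in S^{302}$.
\end{proof}

We turn to approximation. Write $d(g,h)$ for the number of points at which the permutations $g$ and $h$ differ. This metric is invariant under left and right multiplication, so
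\begin{equation}\label{eq:metric}
d(g_1g_2g_3,h_1h_2h_3)\leq\sum_{i=1}^3d(g_i,h_i).
\end{equation}

\begin{proposition}\label{prop:approximation}
Let $g$ be an even permutation.
\begin{enumerate}
\item[(i)] There is an even $h\in S^{36}$ with $d(g,h)\leq\rho N$.
\item[(ii)] If $g$ moves $s\leq N$ points, there is an even $h\in S^{150}$ with $d(g,h)\leq\rho s$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) By Lemma \ref{lem:three} with $F=[n]$, write $g=g_1g_2g_3$ with $g_i\in\Gamma(P_i)$. Proposition \ref{prop:projection}, applied to $\Gamma(P_i)$, gives $h_i\in S^{12}\cap\Gamma(P_i)$ that agrees with $g_i$ on all but at most $5D$ cells. Thus $d(g_i,h_i)\leq20D$. By (\ref{eq:metric}), $h=h_1h_2h_3$ satisfies $d(g,h)\leq60D\leq\rho N$.

(ii) We may assume that $g\neq1$, so $s\geq3$. Choose a set $F$ that contains the support of $g$ and has $\max\{s,4\}$ points. By Lemma \ref{lem:three}, $g=g_1g_2g_3$ with $g_i\in\Gamma(P_i)$, where each $P_i$ has $m\leq s/3\leq N$ cells.

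Fix $i$. Choose a uniformly random injection $\phi:P_i\to[N]$ and, independently, a random coloring. By Proposition \ref{prop:routing}, with probability at least $0.998$ the coloring is regular and some $a\in A$ satisfies $a(T)\subseteq b_{\phi(T)}$ for all $T\in P_i$. Given a regular coloring, the expected number of cells $T$ with $\phi(T)\notin J$ is at most $10Dm/N$. This number therefore exceeds $20Dm/N$ with probability at most $1/2$. Hence there is an outcome in which $a$ exists and at most $20Dm/N$ cells have $\phi(T)\notin J$.

The other cells form a good packing. Let $h_i$ agree with $g_i$ on these cells and fix all other points. Then $h_i$ is even, $h_i\in S^{50}$, and
$$d(g_i,h_i)\leq\frac{80Dm}{N}\leq\frac{\rho s}{3}.$$
Take $h=h_1h_2h_3$ and use (\ref{eq:metric}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $g$ be an even permutation. Part (i) of Proposition \ref{prop:approximation} gives an even $h_1\in S^{36}$ such that $h_1^{-1}g$ moves at most $\rho N\leq N$ points. Applying part (ii) successively $r-1$ times, we find even $h_2,\ldots,h_r\in S^{150}$ such that
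$$g'=h_r^{-1}\cdots h_2^{-1}h_1^{-1}g$$
moves at most $\rho^rN$ points. By (\ref{eq:parameters}) this is at most $N/(8L)$. Since $g'$ is even, Corollary \ref{cor:small} gives $g'\in S^{302}$. Hence
$$g=h_1\cdots h_rg'\in S^{36+150(r-1)+302}=S^{188+150r}.\qedhere$$
\end{proof}

\appendix
\section{Examples}\label{app:examples}

The first example shows that the bound on $|I|$ in Corollary \ref{cor:general} has the right order. Let $1\leq t\leq n/16$, and let $A$ be the setwise stabilizer of a set of size $t$. It is a subgroup, so it equals every power of $A^{-1}A$. If $\Alt([n]\setminus I)\subseteq A$, then $|I|\geq t$. Put $x=n/t$ and $D=\log\binom nt\leq t\log(ex)$. Since $x\geq16$, we have $n/D\geq x/\log(ex)\geq\sqrt x$. Hence
$$\frac{D}{\log(n/D)}\leq\frac{2t\log(ex)}{\log x}\leq3t\leq3|I|.$$

The second example is a spread set whose walk mixes slowly. Let $4$ divide $n$, let $U=[n/2]$, and let $1\leq h\leq n/8$ be an integer. Consider the symmetric set
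$$A=\{a\in S_n;\;|a(U)\cap U|=n/4+h\}.$$
Its density is $\binom{n/2}{n/4+h}^2/\binom{n}{n/2}\geq e^{-Ch^2/n}/(n+1)$, with $C$ universal. So for $2\log(n+1)\leq D\leq n/2$ and large $n$, we can have $\mu(A)\geq e^{-D}$ with $h$ of order $\sqrt{Dn}$.

Given the sets $a(U)$ and $a^{-1}(U)$, a uniform $a\in A$ consists of four independent uniform bijections between sets of size at least $n/8$. By (\ref{eq:falling}), $A$ is $8e$-spread.

The vector $1_U-1_{[n]\setminus U}$ is an eigenvector of the average of the permutation matrices of $A$, with eigenvalue $4h/n$. It lies in the standard representation, which has dimension $n-1$. Let $f_M$ be the density, with respect to $\mu$, of a product of $M$ independent uniform elements of $A$. Plancherel's formula gives
$$\|f_M-1\|_2^2\geq(n-1)(4h/n)^{2M}.$$
So mixing in $L^2$ requires $M=\Omega(\log n/\log(n/D))$. For $D=n/\log^2n$ this tends to infinity, while Theorem \ref{thm:main} shows that $A^{976}$ contains every even permutation once $n$ is large.

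\section{Counting lemmas}\label{app:counting}

The first proof follows Pajor's inductive proof of the Sauer--Shelah lemma \cite{pajor}, with a bias and a large alphabet.

\begin{proof}[Proof of Lemma \ref{lem:thick}]
We use induction on $m$, the case $m=0$ being clear. For $V'\subseteq\{2,\ldots,m\}$, let $p(V')$ be the fraction of $x\in G_1$ for which $B_x$ is thick on $V'$. Let $V'$ be a $\frac13$-random subset of $\{2,\ldots,m\}$, and let $x$ be uniform in $G_1$. By the definition of thickness and the induction hypothesis,
\begin{align*}
\nu\{V;\;B\text{ is thick on }V\}
&=\bE_{V'}\left(\tfrac23\,1_{\{p(V')>0\}}+\tfrac13\,1_{\{p(V')\geq2/3\}}\right)
\geq\bE_{V'}\,p(V')\\
&=\bE_x\,\bP_{V'}\left(B_x\text{ is thick on }V'\right)
\geq\bE_x\frac{|B_x|}{|G_2|\cdots|G_m|}=\frac{|B|}{|G|}.\qedhere
\end{align*}
\end{proof}

The second lemma is a form of Talagrand's inequality on control by several points \cite{talagrand}. We include the induction in order to fix the constants.

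\begin{proof}[Proof of Lemma \ref{lem:six}]
We may replace $\cT$ by its downward closure. Let $\cT_1,\ldots,\cT_6$ be nonempty downward closed families of subsets of $[m]$. Let $u$ be the smallest number of elements omitted by a union $V_1\cup\cdots\cup V_6$ with $V_i\in\cT_i$. We prove by induction on $m$ that
\begin{equation}\label{eq:six}
\prod_{i=1}^6\nu(\cT_i)\leq4^{-u}.
\end{equation}
Taking all six families equal to $\cT$ then gives $u\leq6D/\log4\leq5D$.

The case $m=0$ is clear. For $m\geq1$, let $\alpha_i$ and $\beta_i$ be the measures of the two sections
$$\{V\subseteq[m-1];\;V\in\cT_i\}\qquad\text{and}\qquad\{V\subseteq[m-1];\;V\cup\{m\}\in\cT_i\}.$$
Then $\alpha_i>0$ and $0\leq\beta_i\leq\alpha_i$. Put $t=\max_i\beta_i/\alpha_i$. The induction hypothesis, applied to the first section of each family, gives $\prod_i\alpha_i\leq4^{-(u-1)}$. If $t>0$, we may instead use the second section for one index that attains the maximum. The element $m$ is then covered, so $t\prod_i\alpha_i\leq4^{-u}$. Thus in all cases
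$$\max\{t,1/4\}\prod_{i=1}^6\alpha_i\leq4^{-u}.$$

The function $\varphi(t)=((2+t)/3)^6$ is increasing and convex, with $\varphi(1/4)<1/4$ and $\varphi(1)=1$. Hence $\varphi(t)\leq\max\{t,1/4\}$ on $[0,1]$, and
$$\prod_{i=1}^6\nu(\cT_i)=\prod_{i=1}^6\frac{2\alpha_i+\beta_i}{3}\leq\varphi(t)\prod_{i=1}^6\alpha_i\leq4^{-u}.$$
This proves (\ref{eq:six}).
\end{proof}

\end{document}
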